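\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\sB}{\mathsf B}
\newcommand{\sP}{\mathsf P}
\newcommand{\se}{\mathsf e}
\newcommand{\ii}{\mathrm i}
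\newcommand{\ww}{\mathtt w}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Total variation spectral gap for stochastic PE]{Strong Feller property and total variation spectral gap for the stochastic primitive equations, down to a single Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the three-dimensional primitive equations with finite-rank additive Brownian forcing are strong Feller and have a spectral gap in weighted total variation on $H^1$. The only hypothesis is a qualitative H\"ormander condition: under the nonlinearity, the forcing profiles generate a dense subspace of some Gevrey class. This condition is open. It covers the phase-complete Fourier forcing, of rank at least four, for which Lin, Liu and Lu obtained a logarithmic Wasserstein gap, and it holds for an explicit forcing of rank one. The same proof gives the strong Feller property and total variation mixing for the two-dimensional Navier--Stokes equations under the degenerate forcing of Hairer and Mattingly.

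The main step is a Malliavin observability estimate whose cost at frequency $N$ is $\exp(N^{\gamma})$ with $\gamma<2$, so that viscosity beats it on arbitrarily short time intervals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the stochastic primitive equations on $\T^3=(\R/2\pi\Z)^3$,
\begin{equation}\label{eq:intro}
\begin{gathered}
 dv+\bigl[(v\cdot\nabla_h)v+w\,\partial_zv-\nu\Delta v+\nabla_hp\bigr]dt=\sum_{j=1}^mb_j\,dW^j_t,\\
 \partial_zp=0,\qquad \nabla_h\cdot v+\partial_zw=0 .
\end{gathered}
\end{equation}
The horizontal velocity $v$ is even in $z$, the vertical velocity $w$ is odd, and $\nu>0$ is arbitrary. The $W^j$ are finitely many independent Brownian motions. Strong solutions are global \cite{CT,DGTZ,GHKVZ} and define a Markov semigroup $P_t$ on $H^1$.

Invariant measures were constructed in \cite{GHKVZ}. Exponential mixing under bounded degenerate noise was proved in \cite{BGN}, and unique ergodicity under nondegenerate white noise in \cite{Agresti}. The closest earlier work is that of Lin, Liu and Lu \cite{LLL}. They treat finite-rank Brownian forcing by trigonometric polynomials. They require that each forced horizontal frequency carry both phases, and that every Fourier mode be generated exactly by the nonlinearity. These conditions force $m\ge4$. Their conclusion is a spectral gap for a Wasserstein cost with logarithmic modulus, and exponential mixing against Lipschitz observables.

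A Wasserstein distance is the customary choice for finite-rank noise. The strong Feller property, which leads to total variation convergence, has been obtained for equations of this type when all modes, or all but finitely many, are forced \cite{FM,EH}. Hairer and Mattingly \cite{HM06,HM08,HM11} developed the asymptotic strong Feller property in order to do without it. To our knowledge it has remained undecided under finite-rank forcing, even for the two-dimensional Navier--Stokes equations. We show that it holds.

\medskip
\noindent\textbf{Main Theorem.} \emph{Suppose that the profiles $b_j$ satisfy the H\"ormander condition of Definition~\ref{def:H}. Then $P_t$ is strong Feller on $H^1$ for every $t>0$ and has a spectral gap in the total variation norm weighted by $\exp(\kappa\|u\|_{L^2}^2)$. The condition is open, is implied by the hypotheses of \cite{LLL}, and is satisfied by an explicit forcing with $m=1$.}
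\medskip

Precise statements are Theorems~\ref{thm:main} and~\ref{thm:scope}, and Corollary~\ref{cor:NS} treats Navier--Stokes. The argument is local in time, so it needs no moment bound on the Jacobian and no Lyapunov function beyond the energy.

\subsection{Observability below the parabolic threshold}
Let $J$ and $\cA$ be the derivatives of the time-$T$ solution map in the initial state and in the noise. For fixed $T$, \cite{LLL} proves
$JJ^*\le e^{CN^2}\cA\cA^*+Ce^{-cN^2}I$
on an event of positive probability. Cost and dissipation are there of the same order. We prove, with overwhelming probability and for short times $T\ge N^{-2}$,
\begin{equation}\label{eq:intro-obs}
 JJ^*\le e^{CN^{7/4}\log N}\cA\cA^*+e^{-\nu N^2T/4}I .
\end{equation}
Dissipation now wins on intervals whose lengths are summable. On each interval we use the regularized Malliavin inverse of \cite{HM06}, and we sum the resulting gradient bounds in the manner of Lebeau and Robbiano \cite{LR}. The link between null controllability and the strong Feller property is classical for linear equations; see \cite{LX1}, and \cite{LX2} for its asymptotic counterpart.

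We take from \cite{LLL} the scheme of recovering Lie brackets from a stochastic Taylor expansion, by means of a mean-square bound for iterated integrals, independent time cells and a net. There the cells are exponentially short, and this produces the cost $e^{CN^2}$. Two changes make polynomially short cells sufficient. The Carbery--Wright inequality \cite{CW} gives each cell a success probability independent of the degree of the expansion. A Galerkin approximation lets us place the net on adjoint states, whose dimension is polynomial in $N$, instead of on Taylor coefficients, whose number is exponential.

\subsection{From qualitative to quantitative generation}
Estimate \eqref{eq:intro-obs} needs brackets of length less than $N^2$ that resolve frequency $N$. We show that density alone provides them. Products of approximate modes reach higher frequencies but amplify the errors. The new approximations are then used to correct their own errors, which restores the accuracy without lengthening the brackets. This is a Newton-type scheme, in the spirit of the Solovay--Kitaev theorem \cite{DN}. It starts from finitely many approximations, so the H\"ormander condition is open. Openness in turn reduces the rank-one example to an algebraic computation with two fields. Generation by the nonlinearity goes back to \cite{AS,HM06}, and the interaction formula \eqref{eq:channels} is from \cite{LLL}.

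\section{Setting and main results}

Write points of $\T^3$ as $(x,z)$ and normalize Lebesgue measure. Let $H$ be the space of mean-zero fields $u\in L^2(\T^3;\R^2)$ that are even in $z$ and have divergence-free vertical average. The projection $\sP$ applies the two-dimensional Leray projection to the vertical average and leaves the remainder unchanged. Put $A=-\Delta$, $w(f)=-\int_0^z\nabla_h\cdot f$, and
\[
 B(f,g)=\sP\bigl(f\cdot\nabla_hg+w(f)\partial_zg\bigr),\qquad \sB(f,g)=B(f,g)+B(g,f).
\]
With $b_j\in H$ and $Qy=\sum_jy_jb_j$, equation \eqref{eq:intro} becomes
\begin{equation}\label{eq:pe}
 du=F(u)\,dt+Q\,dW,\qquad F(u)=-\nu Au-B(u,u).
\end{equation}
Its solution with initial state $u$ and driver $\omega$ is $\Phi_t(u,\omega)$, or simply $u_t$. We write $\Omega_T=C_0([0,T];\R^m)$, with norm $\|\cdot\|_\infty$.

Let $\phi(k,n,\mathsf a)=e^{\ii k\cdot x}\cos(nz)\,\mathsf a$ and $k^\perp=(-k_2,k_1)$. The normalized real and imaginary parts of $\phi(k,n,e_i)$ for $n\ge1$ and of $\phi(k,0,k^\perp)$ form an orthonormal basis $\mathscr B$ of $H$. We call its elements \emph{modes}. The frequency $n_\phi\ge1$ of a mode is defined by $A\phi=n_\phi^2\phi$, and $\Pi_N$ projects onto the modes with $n_\phi\le N$. For a fixed $\alpha\in(0,1]$, the Gevrey spaces $\HH_{r,s}\subset H$ have the norms
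\[
 \|f\|_{r,s}^2=\sum_{\ell\in\Z^3\setminus\{0\}}|\ell|^{2s}e^{2r|\ell|^\alpha}|\hat f_\ell|^2 .
\]
We set $H^s=\HH_{0,s}$ and $\HH_r=\HH_{r,0}$. The case $\alpha=1$ corresponds to real-analytic fields.

\subsection{The H\"ormander condition}
A \emph{monomial} of length one is a profile $b_j$. If $g_1,g_2$ are monomials of lengths $l_1,l_2$, then $\sB(g_1,g_2)$ is a monomial of length $l_1+l_2$. Let $\cG=\cG(b_1,\dots,b_m)$ be the real span of all monomials.

\begin{definition}\label{def:H}
The forcing satisfies the \emph{H\"ormander condition} if, for some $\alpha\in(0,1]$ and $r>0$, the profiles belong to $\HH_{2r}$ and $\cG$ is dense in $\HH_r$.
\end{definition}

By \eqref{eq:E1}, $\sB$ loses an arbitrarily small amount of radius, so $\cG\subset\HH_r$. No rate of approximation is assumed, and no mode need belong to $\cG$.

\subsection{Main results}
For a signed measure $\sigma$ on $H^1$ put $\|\sigma\|_V=\int V\,d|\sigma|$ and $\|\sigma\|_{\TV}=|\sigma|(H^1)$.

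\begin{theorem}\label{thm:main}
Assume the H\"ormander condition.
\begin{enumerate}
\item For every $t>0$, the map $u\mapsto P_t(u,\cdot)$ is continuous from $H^1$ to total variation. In particular $P_t$ is strong Feller.
\item There is a unique invariant probability $\mu$ on $H^1$. Let $V(u)=\exp(\kappa\|u\|_H^2)$ with $0<\kappa\le\nu/(2\|Q\|_{\R^m\to H}^2)$. Then $\mu(V)<\infty$, and there are $C,c>0$ such that
\begin{equation}\label{eq:gap}
 \|\mu_1P_t-\mu_2P_t\|_V\le Ce^{-ct}\|\mu_1-\mu_2\|_V,\qquad t\ge0,
\end{equation}
for all probabilities $\mu_1,\mu_2$ on $H^1$. In particular, $\|P_t(u,\cdot)-\mu\|_V\le C'e^{-ct}V(u)$ for all $u\in H^1$.
\end{enumerate}
\end{theorem}

For the rank-one example, let $\se=(1,2^{1/3})$, $q_1=(1,0)$, $q_2=(0,1)$, $q_3=(-1,-1)$ and $q_4=q_1$. Define
\begin{equation}\label{eq:profile}
 b^\varepsilon=\bigl(1+\varepsilon\Psi(x)\bigr)\cos z\;\se,\qquad
 \Psi(x)=\sum_{s=1}^3\sum_{j=2}^6\cos\Bigl((jq_s+q_{s+1})\cdot x+\frac\pi4j(j-1)\Bigr).
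\end{equation}

\begin{theorem}\label{thm:scope}
\begin{enumerate}
\item If $(b_j)$ satisfies the H\"ormander condition with parameters $(\alpha,r)$, then every $m$-tuple close enough to it in $\HH_{2r}$ satisfies it with $(\alpha,r/4)$.
\item The condition holds if the profiles are trigonometric polynomials and $\cG\supset\mathscr B$.
\item For every sufficiently small $\varepsilon\ne0$, it holds with $m=1$ and $b_1=b^\varepsilon$.
\end{enumerate}
\end{theorem}

By \cite[Proposition~4.13]{LLL}, the quantitative quadratic saturation assumed there is equivalent to $\cG\supset\mathscr B$. Thus (2) contains the forcing class of \cite{LLL}, with phase completeness removed. Rank one is of course optimal. Since total variation dominates every bounded Wasserstein distance, Theorem~\ref{thm:main} also strengthens the mixing estimate in \cite[Corollary~2.5]{LLL}.

\begin{corollary}\label{cor:NS}
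Theorem~\ref{thm:main} holds for the Navier--Stokes equations on $\T^2$, with $H$ the space of mean-zero divergence-free velocity fields and $B$ the usual nonlinearity. In particular, it holds when the noise acts on both phases of a finite set of wave vectors that generates $\Z^2$ and contains two vectors of different lengths.
\end{corollary}

\begin{remark}
We do not know whether density of $\cG$ in $H$ alone, or mere smoothness of the profiles, would suffice. For their class of forcing, Lin, Liu and Lu also prove that $\mu$ has full support and that their cost contracts at small distances. We do not claim these two properties for the larger class. When $\mu$ has full support, Theorem~\ref{thm:main}(1) gives $P_t(u,\cdot)\ll\mu$ for all $u\in H^1$ and $t>0$. Indeed, if $\mu(\Gamma)=0$, then $P_t(\cdot,\Gamma)$ is continuous and vanishes $\mu$-almost everywhere.
\end{remark}

\section{An observability criterion for the strong Feller property}\label{sec:criterion}

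In this section and in Section~\ref{sec:obs}, the symbols $\|\cdot\|$ and $\ip\cdot\cdot$, and all adjoints, refer to $X=H^2$. We put $Y=\HH_{\rho,2}$. The open balls of radius $R$ about zero in $X$ and $Y$ are $\mathcal U(R)$ and $\mathcal B(R)$, so that $\mathcal B(R)\subset\mathcal U(R)$. The constants $T_R,C_R$ are those of Lemma~\ref{lem:local}. Let $J_{s,t}$ be the tangent flow along $\Phi_t(u,W)$, and set
\[
 J=J_{0,T},\qquad \cA\mathsf h=\int_0^TJ_{s,T}Q\mathsf h(s)\,ds,\quad \mathsf h\in L^2(0,T;\R^m).
\]

\begin{assumption}\label{ass:obs}
There are $\rho_0>0$ and $\gamma\in(0,2)$ such that $b_j\in\HH_{\rho_0,4}$ and the following holds for every $\rho\in(0,\rho_0]$ and $R\ge1$. If $N$ is large enough, $T=T(N):=8\nu^{-1}N^{\gamma-2}$ and $u\in\mathcal B(R)$, then
\begin{equation}\label{eq:ass}
 JJ^*\le e^{N^\gamma}\cA\cA^*+e^{-2N^\gamma}I
\end{equation}
on $\{\|W\|_\infty\le1/2\}$, outside an event of probability at most $e^{-N^2}$. The event may depend on $u$, but the threshold for $N$ does not.
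\end{assumption}

\begin{theorem}\label{thm:criterion}
Under Assumption~\ref{ass:obs}, the map $u\mapsto P_t(u,\cdot)$ is continuous from $H^1$ to total variation for every $t>0$.
\end{theorem}

\subsection{A gradient estimate on one interval}
We localize in the driver. For $T=T(N)$ put
\[
 \chi(\omega)=\min\bigl\{1,(2-T^{-1/4}\|\omega\|_\infty)_+\bigr\},\qquad
 \mathcal K_N\varphi(u)=\E\bigl[\chi(W)\varphi(\Phi_T(u,W))\bigr].
\]

\begin{lemma}\label{lem:step}
Fix $\rho\le\rho_0$ and $R\ge1$, and let $N$ be large. Let $R_1\le R$ and $R_2=R_1+5C_RT^{1/4}$. If $\varphi\in C^1_b(\mathcal U(R_2))$, then $\mathcal K_N\varphi\in C^1_b(\mathcal U(R_1))$ and
\[
 \sup_{\mathcal B(R_1)}\|D\mathcal K_N\varphi\|\le e^{7N^\gamma}\|\varphi\|_\infty+2e^{-N^\gamma}\sup_{\mathcal B(R_2)}\|D\varphi\| .
\]
\end{lemma}

\begin{proof}
We may assume $4T^{1/4}\le1/2$ and $T\le T_R$. For $\|\omega\|_\infty\le4T^{1/4}$, Lemma~\ref{lem:local} shows that $\Phi_T(\cdot,\omega)$ maps $\mathcal U(R_1)$ into $\mathcal U(R_2)$ and $\mathcal B(R_1)$ into $\mathcal B(R_2)$. It also shows that $J$, $\cA$ and their derivatives in $\omega$ are bounded. This gives the $C_b^1$ property.

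Fix $u\in\mathcal B(R_1)$ and a unit vector $\xi\in X$. Put
\[
 \lambda=e^{-3N^\gamma},\qquad \mathsf R=(\cA\cA^*+\lambda)^{-1},\qquad \mathsf h=\cA^*\mathsf RJ\xi .
\]
Then $J\xi=\cA\mathsf h+\lambda\mathsf RJ\xi$, and hence
\begin{equation}\label{eq:split}
 D\mathcal K_N\varphi(u)\xi=\E\bigl[D\varphi(\Phi_T)\cA(\chi\mathsf h)\bigr]+\E\bigl[\chi\,D\varphi(\Phi_T)\lambda\mathsf RJ\xi\bigr].
\end{equation}
Always $\|\lambda\mathsf RJ\|\le\|J\|\le C$. When \eqref{eq:ass} holds, $JJ^*\le e^{N^\gamma}\mathsf R^{-1}$, so
$\|\lambda\mathsf RJ\|^2\le e^{N^\gamma}\lambda^2\|\mathsf R\|\le e^{-2N^\gamma}$.
The second term of \eqref{eq:split} is therefore at most $(e^{-N^\gamma}+Ce^{-N^2})\sup_{\mathcal B(R_2)}\|D\varphi\|$.

For the first term, let $\tilde\chi$ be a Lipschitz cutoff that equals one for $\|\omega\|_\infty\le3T^{1/4}$ and vanishes for $\|\omega\|_\infty\ge4T^{1/4}$. On the support of $\chi$, the Malliavin derivative of $\tilde\chi\varphi(\Phi_T)$ is $\cA^*\nabla\varphi(\Phi_T)$. Integration by parts and the $L^2$ bound for the Skorokhod integral \cite[Section~1.3]{Nualart} bound the first term by
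\[
 \|\varphi\|_\infty\bigl(\E\|\chi\mathsf h\|^2+\E\|\mathcal D(\chi\mathsf h)\|_{\rm HS}^2\bigr)^{1/2}.
\]
Both $\mathsf h$ and its Fr\'echet derivative in $\omega$ are bounded by $C\lambda^{-2}$. The orthonormal basis $\sqrt{2/T}\cos((j-\frac12)\pi t/T)e_i$ of $L^2(0,T;\R^m)$ has primitives whose squared sup norms sum to $mT$. Hence $\|\mathcal D\mathsf h\|_{\rm HS}\le C\lambda^{-2}$. Also $\|\mathcal D\chi\|\le T^{1/4}$. The first term is thus at most $Ce^{6N^\gamma}\|\varphi\|_\infty$.
\end{proof}

\subsection{Proof of the criterion}
\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We use throughout that $\|P_t(u,\cdot)-P_t(u',\cdot)\|_{\TV}$ is nonincreasing in $t$.

\emph{Step 1: Gevrey data.} We claim that for all $\rho\le\rho_0$, $R\ge1$ and $t,\epsilon>0$ there is $C$ such that
\begin{equation}\label{eq:almostLip}
 \|P_t(u,\cdot)-P_t(u',\cdot)\|_{\TV}\le C\|u-u'\|+\epsilon,\qquad u,u'\in\mathcal B(R).
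\end{equation}
Fix an integer $k\ge8/(2-\gamma)$, and put $N_j=(j+j_0)^k$ and $\tau_j=T(N_j)$. Then $\sum_j\tau_j^{1/4}\to0$ as $j_0\to\infty$. Choose $j_0$ so large that Lemma~\ref{lem:step}, with $R+1$ in place of $R$, applies to every $N_j$, and that
\[
 5C_{R+1}\sum_j\tau_j^{1/4}\le1,\qquad t_\infty:=\sum_j\tau_j\le t,\qquad 8m\sum_j\tau_j^{1/2}\le\epsilon .
\]
Let $\varphi$ be a $C^1_b$ function of finitely many modes with $|\varphi|\le1$. Set $\psi_n=\mathcal K_{N_1}\cdots\mathcal K_{N_n}\varphi$. Applying Lemma~\ref{lem:step} on successive balls, all of radius at most $R+1$, we get
\[
 \sup_{\mathcal B(R)}\|D\psi_n\|\le\sum_{j\ge1}e^{7N_j^\gamma}\prod_{i<j}2e^{-N_i^\gamma}+\|D\varphi\|_\infty\prod_{i\le n}2e^{-N_i^\gamma}.
\]
The series has a finite sum $C$, because $N_j^{-\gamma}\sum_{i<j}N_i^\gamma\to\infty$. The last term tends to zero as $n\to\infty$.

By Doob's inequality, the $j$th cutoff differs from one with probability at most $4m\tau_j^{1/2}$. So $|\psi_n-P_{t_n}\varphi|\le\epsilon/2$ on $\mathcal B(R)$, where $t_n=\tau_1+\dots+\tau_n$. Since $\mathcal B(R)$ is convex and paths are continuous in $H$, letting $n\to\infty$ gives
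\[
 |P_{t_\infty}\varphi(u)-P_{t_\infty}\varphi(u')|\le C\|u-u'\|+\epsilon .
\]
The supremum over such $\varphi$ is the total variation distance, and \eqref{eq:almostLip} follows.

\emph{Step 2: Data in $X$.} Let $u,u'\in\mathcal U(R)$. Choose $t_0\le\min\{T_R,t/2\}$ with $\PP\{\sup_{s\le t_0}|W_s|>1\}\le\epsilon$. Off this event, Lemma~\ref{lem:local} places $\Phi_{t_0}(u,W)$ and $\Phi_{t_0}(u',W)$ in a fixed ball of $\HH_{\rho,2}$ with $\rho=\min\{\rho_0,\nu t_0/2\}$. Their distance in $X$ is at most $C_R\|u-u'\|$. The Markov property and \eqref{eq:almostLip} then give
$\|P_t(u,\cdot)-P_t(u',\cdot)\|_{\TV}\le C\|u-u'\|+3\epsilon$.
As $\epsilon$ is arbitrary, $u\mapsto P_t(u,\cdot)$ is continuous on $X$.

\emph{Step 3: Data in $H^1$.} Let $u^n\to u$ in $H^1$, and drive all solutions by the same noise. By the Markov property,
\[
 \|P_t(u^n,\cdot)-P_t(u,\cdot)\|_{\TV}\le\frac2t\int_0^{t/2}\E\|P_{t/2}(u^n_s,\cdot)-P_{t/2}(u_s,\cdot)\|_{\TV}\,ds .
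\]
By Lemma~\ref{lem:dep}, $u_s^n\to u_s$ in $X$ in measure with respect to $ds\otimes\PP$. Step~2 and dominated convergence finish the proof.
\end{proof}

\section{Spectral gap for the primitive equations}

We first record the Lyapunov and irreducibility estimates, which use no nondegeneracy. We then make the H\"ormander condition quantitative, deduce Assumption~\ref{ass:obs}, and construct the rank-one example.

\subsection{Lyapunov structure and irreducibility}

\begin{lemma}\label{lem:lyap}
For $V$ as in Theorem~\ref{thm:main}, there is $C_V\ge1$ with $P_tV\le e^{-t}V+C_V$. Moreover, for all $R,\epsilon>0$ and all sufficiently large $T$,
\begin{equation}\label{eq:access}
 \inf\bigl\{P_T(u,\{\|\cdot\|_{H^1}<\epsilon\}):u\in H^1,\ \|u\|_H\le R\bigr\}>0 .
\end{equation}
\end{lemma}

\begin{proof}
By It\^o's formula, the drift of $V(u_t)$ is at most
\[
 \kappa V\bigl(-2\nu\|u\|_{H^1}^2+\|Q\|_{\rm HS}^2+2\kappa\|Q\|^2\|u\|_H^2\bigr)\le\kappa V\bigl(\|Q\|_{\rm HS}^2-\nu\|u\|_H^2\bigr)\le C_V-V .
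\]
Localization and Fatou's lemma give the first claim.

Suppose now that $\sup_{t\le T}|W_t|\le\delta$, an event of positive probability. The field $y=u_t-QW_t$ solves
$\partial_ty+\nu Ay+B(y+QW,y+QW)=-\nu AQW$.
Test with $y$ and with $Ay$, and use \eqref{eq:E0} together with $\|B(f,QW)\|_H\le C\delta\|f\|_{H^1}$. For small $\delta$ this gives
\begin{align*}
 \tfrac d{dt}\|y\|_H^2+\nu\|y\|_{H^1}^2&\le C\delta^2,\\
 \tfrac d{dt}\|y\|_{H^1}^2+\nu\|y\|_{H^2}^2&\le C\|y\|_{H^1}^2\|y\|_{H^2}^2+C\delta^2,
\end{align*}
with $C$ independent of $T$. By the first inequality, $\|y\|_{H^1}^2\le R^2/(\nu T)+C\delta^2/\nu$ at some time in $[0,T]$. If $T$ is large and $\delta$ is small, the second keeps $\|y\|_{H^1}^2$ below $R^2/(\nu T)+2C\delta^2/\nu$ from then until time $T$. This proves \eqref{eq:access}.
\end{proof}

\subsection{Quantitative Fourier generation}
We complexify $\sB$ bilinearly. For $n_1,n_2\ge1$, a direct computation gives
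\begin{equation}\label{eq:channels}
\begin{gathered}
 \sB\bigl(\phi(k,n_1,\mathsf a),\phi(l,n_2,\mathsf b)\bigr)=\tfrac\ii2\phi(k+l,n_1+n_2,\Gamma^+)+\tfrac\ii2\sP\phi(k+l,n_1-n_2,\Gamma^-),\\
 \Gamma^\pm=(n_1^{-1}Z^{\mathsf T}\mp n_2^{-1}Z)\xi^\pm,\qquad Z=\mathsf a\mathsf b^{\mathsf T},\qquad \xi^\pm=n_1l\mp n_2k .
\end{gathered}
\end{equation}
Taking linear combinations in $\mathsf a,\mathsf b$, we may let $Z$ be any $2\times2$ matrix. We use three cases, which also appear in \cite[Section~4.3]{LLL}.

\begin{enumerate}
\item[(I)] \emph{If $n_1\ne n_2$ and $k\wedge l\ne0$, then $Z\mapsto(\Gamma^+,\Gamma^-)$ is bijective.} Write $Z=Z_s+\theta\mathbb J$, with $Z_s$ symmetric and $\mathbb J$ the rotation by $\pi/2$. Put $d_\pm=n_1^{-1}\pm n_2^{-1}\ne0$. If $\Gamma^\pm=0$, then $Z_s\xi^\pm=\theta(d_\pm/d_\mp)\mathbb J\xi^\pm$. The symmetry of $Z_s$ gives $\theta(d_+/d_-+d_-/d_+)\,\xi^+\wedge\xi^-=0$. Since $\xi^+\wedge\xi^-\ne0$, we get $\theta=0$ and then $Z_s=0$.
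\item[(II)] If $n_1\ne n_2$ and $l=-k\ne0$, the two matrices $Z=n_2k^\perp k^{\mathsf T}\mp n_1k(k^\perp)^{\mathsf T}$ give respectively
$(\Gamma^+,\Gamma^-)=(2(n_1+n_2)|k|^2k^\perp,0)$ and $(0,2(n_2-n_1)|k|^2k^\perp)$.
\item[(III)] If $n_1=n_2=1$, $q=k+l\ne0$ and $\mathsf a=\mathsf b=q+q^\perp$, the product equals $\ii|q|^2\phi(q,0,q^\perp)$.
\end{enumerate}

\begin{lemma}\label{lem:halving}
There are $C,a_0>0$ such that every mode is a finite sum $\phi=\sum_ic_i\sB(\phi_i',\phi_i'')$, where $\phi_i',\phi_i''$ are modes of frequency at most $n_\phi/2+4$ and $\sum_i|c_i|\le Cn_\phi^{a_0}$.
\end{lemma}

\begin{proof}
Let $\phi$ have horizontal frequency $q$ and vertical level $n$. If $n\ge3$, take distinct $n_1,n_2$ within one of $n/2$ with $n_1+n_2=n$. If $n\in\{1,2\}$, take $(n_1,n_2)=(n+1,1)$. If $n=0$, take $n_1=n_2=1$.

For $q\ne0$, choose $k$ within distance two of $q/2$ with $k\wedge q\ne0$, and put $l=q-k$. Use (I) if $n\ge1$ and (III) if $n=0$. For $q=0$, use (II) with $k=e_1,e_2$. After multiplication by $n_1n_2$, the map in (I) has integer entries of polynomial size. Its inverse is therefore polynomially bounded, by Cramer's rule. Finally take real and imaginary parts.
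\end{proof}

We measure errors in norms that penalize only frequencies above a level $n$:
\[
 |f|_{n,r}=\sum_\ell e^{r(|\ell|-n)_+^\alpha}|\hat f_\ell| .
\]

\begin{proposition}\label{prop:generation}
Given $\alpha\in(0,1]$ and $r_0>0$, there are $N_0,\epsilon_0>0$, independent of the forcing, with the following property. Suppose that for each mode with $n_\phi\le N_0$ there is $g\in\cG$ with $|\phi-g|_{0,r_0}<\epsilon_0$. Then:
\begin{enumerate}
\item every mode is a limit of elements of $\cG$ in $\HH_{r_0/2}$;
\item for all large $N$, every mode with $n_\phi\le N$ is within $N^{-2}$, in $H^2$, of a combination of monomials of length at most $N^{7/4}$ whose coefficients have absolute sum at most $e^{N^{7/4}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Norm inequalities.} Let $N\ge1$, $\sigma=N^{-\alpha/2}\le r\le r_0$ and $0\le n,n'\le2N$. Then
\begin{align}
 |f|_{n,r}&\le e^{r(n'-n)_+^\alpha}|f|_{n',r},\label{eq:n1}\\
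 |\sB(f,g)|_{n+n',r-\sigma}&\le CN^2|f|_{n,r}|g|_{n',r},\label{eq:n2}\\
 |(I-\Pi_{n'})f|_{n,r-\sigma}&\le e^{-\sigma(n'-n)_+^\alpha}|f|_{n,r},\label{eq:n3}\\
 \sum_{\psi\in\mathscr B}e^{r(n_\psi-n)_+^\alpha}|\ip f\psi_H|&\le C|f|_{n,r}.\label{eq:n4}
\end{align}
The first follows from the subadditivity of $t\mapsto t_+^\alpha$. The second follows from subadditivity, \eqref{eq:majorant}, and
$|\ell|e^{-\sigma(|\ell|-n)_+^\alpha}\le n+C\sigma^{-1/\alpha}\le CN$.
The third is immediate. The fourth holds because each mode involves boundedly many wave vectors, and conversely. Note also that $|\phi|_{n_\phi,r}\le C$ for every mode.

Put $a=2a_0+5$, $N_j=(3/2)^jN_0$ and $r_{j+1}=r_j-2N_j^{-\alpha/2}$. For large $N_0$, all $r_j$ are at least $r_0/2$. We prove by induction that every mode with $n_\phi\le N_j$ has an approximation $g_\phi\in\cG$ with
\begin{equation}\label{eq:induction}
 |\phi-g_\phi|_{n_\phi,r_j}\le N_j^{-a}.
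\end{equation}
Let $L_j$ and $\Lambda_j\ge1$ bound the lengths and the absolute coefficient sums of these approximations. The case $j=0$ is the hypothesis, with $\epsilon_0=N_0^{-a}$. Assume \eqref{eq:induction}, and write $N=N_j$ and $\sigma=N^{-\alpha/2}$.

\emph{Step 2: Multiplication.} For $n_\phi\le N$ put $\tilde g_\phi=g_\phi$. For $N<n_\phi\le7N/4$, the factors in Lemma~\ref{lem:halving} have frequency at most $7N/8+4\le N$, and we put
$\tilde g_\phi=\sum_ic_i\sB(g_{\phi_i'},g_{\phi_i''})$.
The frequencies of two factors add up to at most $n_\phi+8$. Bilinearity, \eqref{eq:n2} and \eqref{eq:n1} therefore give
\[
 |\phi-\tilde g_\phi|_{n_\phi,r_j-\sigma}\le\epsilon':=CN^{a_0+2-a}\qquad(n_\phi\le7N/4).
\]

\emph{Step 3: Correction.} Let $n_\phi\le3N/2$. Put $e=\phi-\tilde g_\phi$ and $e_\psi=\ip e\psi_H$, and define
$g'_\phi=\tilde g_\phi+\sum_{n_\psi\le7N/4}e_\psi\tilde g_\psi$.
Then
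\[
 \phi-g'_\phi=(I-\Pi_{7N/4})e+\sum_{n_\psi\le7N/4}e_\psi(\psi-\tilde g_\psi).
\]
Apply \eqref{eq:n3} to the first term, and \eqref{eq:n1} and \eqref{eq:n4} to the sum. This gives
\[
 |\phi-g_\phi'|_{n_\phi,r_{j+1}}\le e^{-4^{-\alpha}N^{\alpha/2}}\epsilon'+C\epsilon'^2\le C'N^{-a-1}\le N_{j+1}^{-a}
\]
if $N_0$ is large. The constants depend only on $\alpha$ and $r_0$, so the induction closes.

\emph{Step 4: Complexity.} The correction does not lengthen monomials. Hence we may take $L_{j+1}=2L_j$ and $\Lambda_{j+1}=CN_j^{a_0}\Lambda_j^2$. It follows that
\[
 L_j+\log\Lambda_j\le C2^j\le C'N_j^{\log2/\log(3/2)},
\]
and $\log2/\log(3/2)<7/4$. Moreover $\|f\|_{H^2}\le CN_j^2|f|_{n,r_0/2}$ for $n\le N_j$, and $a\ge5$. So (2) follows from \eqref{eq:induction} with $N_{j-1}<N\le N_j$. Fixing $\phi$ and letting $j\to\infty$ gives (1).
\end{proof}

Since $|f|_{0,r/2}\le C\|f\|_{r,0}$, the H\"ormander condition implies the hypothesis of Proposition~\ref{prop:generation} with $r_0=r/2$.

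\subsection{A subquadratic Malliavin observability estimate}\label{sec:obs}
We return to the notation of Section~\ref{sec:criterion}.

\begin{proposition}\label{prop:obs}
Assume the H\"ormander condition, and fix $\rho\in(0,r/2]$ and $R\ge1$. There is $C$ such that the following holds for all large $N$. If $N^{-2}\le T\le T_R$ and $u\in\mathcal B(R)$, then \eqref{eq:intro-obs} holds on $\Omega_0=\{\|W\|_\infty\le1/2\}$, outside an event of probability at most $e^{-N^2}$.
\end{proposition}

Throughout the proof $N$ is large, and
\[
 L=\lceil N^{7/4}\rceil,\qquad M=\lceil N^{2/\alpha}\rceil,\qquad \eta=e^{-\rho M^\alpha},\qquad E=\Pi_MX .
\]
Thus $L=o(M)$, and $M^{CL}\eta\to0$ for every fixed $C$. Let $F_M=\Pi_MF$ on $E$. By \eqref{eq:E1}, in either of the norms of $X$ and $Y$,
\begin{equation}\label{eq:galerkin-bounds}
 \|\Pi_MB(f,g)\|\le CM^{3/2}\|f\|\|g\| .
\end{equation}
In particular, $F_M$ and $DF_M$ are $O(M^2)$ on bounded subsets of $E$, in either norm. For a monomial $g$, let $g^M$ be the same expression formed with $\Pi_Mb_j$ and $\Pi_M\sB$. Put
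\[
 \Theta(p)=\max_g|\ip pg|,\qquad \Theta_M(p)=\max_g|\ip p{g^M}|,
\]
where the maxima run over monomials of length at most $L$.

\begin{lemma}\label{lem:monomials}
A monomial $g$ of length $l\le L$ satisfies
\[
 \|g\|_Y\le M^{2l},\qquad \|g^M\|\le M^{2l},\qquad \|g-g^M\|\le M^{4l-2}\eta .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:E1}, a product that gives up radius $\rho/L$ costs a factor $CL^{3/(2\alpha)}\le CM^{3/2}$. There are $l-1$ products, and $b_j\in\HH_{2\rho,2}$. This gives the first bound. The second follows from \eqref{eq:galerkin-bounds}. For $g=\sB(g_1,g_2)$,
\[
 \|g-g^M\|\le\eta\|g\|_Y+CM^{3/2}\bigl(\|g_1-g_1^M\|\|g_2\|+\|g_1^M\|\|g_2-g_2^M\|\bigr),
\]
and the third bound follows by induction.
\end{proof}

Consider on $E\times E$ the Galerkin system together with its adjoint, both solved forward in time:
\begin{equation}\label{eq:galerkin}
 dv=F_M(v)\,dt+\Pi_MQ\,dW,\qquad \dot\pi=-DF_M(v)^*\pi .
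\end{equation}
By the cancellation in \eqref{eq:E0}, this is a globally defined Markov process. Note that $Q^*\pi=(\ip\pi{b_j})_j$.

\begin{lemma}\label{lem:cell}
Fix $R'\ge1$, and let $M^{-65}\le\tau\le M^{-64}$. For deterministic initial data with $\|v_0\|\le R'$ and $\|\pi_0\|\le2$, with probability at least $1/2$,
\begin{equation}\label{eq:cell}
 \Theta_M(\pi_0)\le M^{300L}\|Q^*\pi\|_{L^2(0,\tau)}+M^{-L}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Brackets.} For vector fields on $E$ write $\ad_UG=[U,G]=DG\,U-DU\,G$. Put
\[
 \cL_i=\ad_{b_i^M}\quad(1\le i\le m),\qquad \cL_0=\ad_{F_M}+\tfrac12\sum_{i=1}^m\cL_i^2 .
\]
With $W^0_t=t$, It\^o's formula gives, for every polynomial field $G$,
\begin{equation}\label{eq:ito}
 d\ip\pi{G(v)}=\sum_{i=0}^m\ip\pi{\cL_iG(v)}\,dW^i .
\end{equation}
For a word $\ww=(i_1,\dots,i_k)$ in the letters $0,\dots,m$, put $|\ww|=k$ and
\[
 G_{j,\ww}=\cL_{i_1}\cdots\cL_{i_k}b_j^M,\qquad c_{j,\ww}=\ip{\pi_0}{G_{j,\ww}(v_0)}.
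\]

If $g=\sB(g_1,g_2)$, then $g^M=[g_1^M,[F_M,g_2^M]]$. By the Jacobi identity, also
$\ad_{g^M}=[\ad_{g_1^M},[\ad_{F_M},\ad_{g_2^M}]]$.
By induction, for $g$ of length $l$, the field $g^M$ is a sum of at most $4^{l-1}$ signed terms. Each term applies $l-1$ operators $\cL_i$ with $i\ge1$ and $l-1$ operators $\ad_{F_M}$, in some order, to some $b_j^M$. Substituting $\ad_{F_M}=\cL_0-\frac12\sum_i\cL_i^2$, we find $j$ and $\ww_*$ with
\begin{equation}\label{eq:theta-c}
 |\ww_*|\le3L,\qquad \Theta_M(\pi_0)\le C^L|c_{j,\ww_*}|\le M^L|c_{j,\ww_*}| .
\end{equation}

\emph{Step 2: Taylor remainder.} Let $K=10L$, and let $I_\ww$ be the iterated It\^o integrals of Appendix~\ref{app:B}. Iterating \eqref{eq:ito} gives
\[
 \ip{\pi_t}{b_j}=Z(t)+\mathcal R(t),\qquad Z(t)=\sum_{|\ww|\le K}c_{j,\ww}I_\ww(t).
\]
Here $\mathcal R$ is the sum, over $|\ww|=K+1$, of the corresponding iterated integrals of $\ip\pi{G_{j,\ww}(v)}$.

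Stop the integrands when $|W|$ first reaches one. This occurs before time $\tau$ with probability at most $1/8$. Until then, $v$ and $\pi$ stay in fixed balls on $[0,\tau]$, because $\tau M^2\to0$.

Apply Cauchy's estimates on complex balls whose radii decrease by $1/(K+1)$ at each step. Each $\cL_i$ then costs at most $C(M^2K+K^2)\le CM^3$. Hence the stopped integrands are bounded by $C(CM^3)^{K+1}$. Each integration contributes a factor at most $\tau^{1/2}$ in $L^2(\PP)$. By Chebyshev's inequality, with probability at least $3/4$ there is no stopping and
\begin{equation}\label{eq:remainder}
 \|\mathcal R\|_{L^2(0,\tau)}\le(M^4\tau^{1/2})^K=M^{40L}\tau^{5L}.
\end{equation}

\emph{Step 3: Anti-concentration.} By Lemma~\ref{lem:CW} and $K=o(M)$, with probability at least $3/4$,
\[
 |c_{j,\ww_*}|\le M^{10L}(M^3/\tau)^{3L+1}\|Z\|_{L^2(0,\tau)}\le M^{22L}\tau^{-4L}\|Z\|_{L^2(0,\tau)}.
\]
Together with \eqref{eq:theta-c} and \eqref{eq:remainder}, this yields, with probability at least $1/2$,
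\[
 \Theta_M(\pi_0)\le M^{23L}\tau^{-4L}\|Q^*\pi\|_{L^2(0,\tau)}+M^{63L}\tau^L .
\]
The bounds on $\tau$ give \eqref{eq:cell}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:obs}]
Let $p_t=J_{t,T}^*\xi$, so that $\dot p=-DF(u_t)^*p$ and $\cA^*\xi=Q^*p$. We must show that, simultaneously for all $\xi\in X$,
\begin{equation}\label{eq:goal}
 \|p_0\|^2\le e^{CN^{7/4}\log N}\|Q^*p\|_{L^2(0,T)}^2+e^{-\nu N^2T/4}\|p_T\|^2 .
\end{equation}
On $\Omega_0$, Lemma~\ref{lem:local} bounds $\|u_t\|_Y$ by a constant. Hence \eqref{eq:E2} gives
\begin{equation}\label{eq:adjoint}
 \tfrac d{dt}\|p\|^2\ge\nu\|p\|_{H^3}^2-C\|p\|^2,\qquad \|\Pi_N\dot p\|\le CN^2\|p\| .
\end{equation}
Divide $[0,T]$ into $\lceil TM^3\rceil$ equal \emph{blocks}, of length $h\in[M^{-3}/2,M^{-3}]$. Divide each block into $M^{61}$ equal \emph{cells}, whose length $\tau$ is then admissible in Lemma~\ref{lem:cell}.

Fix a block $\mathsf I=[s,s+h]$, and let $t_i$ be the left endpoints of its cells. Solve \eqref{eq:galerkin} on $\mathsf I$ with $v_s=\Pi_Mu_s$. Since $hM^2\to0$, on $\Omega_0$ we have $\|v_t\|_Y\le R'$ for a fixed $R'$, and $\|\pi_t\|\le2\|\pi_s\|$.

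\emph{Step 1: All Galerkin adjoints at once.} Take a deterministic $M^{-304L}$-net of the unit ball of $E$. As $\dim E\le CM^3$, it can be chosen with at most $e^{M^5}$ points. If $\pi_s$ is a point of the net, then $(v,\pi)$ is adapted. Say that cell $i$ \emph{fails} if $\|v_{t_i}\|\le R'$, $\|\pi_{t_i}\|\le2$, and the translate of \eqref{eq:cell} to that cell is false. By Lemma~\ref{lem:cell}, each cell fails with conditional probability at most $1/2$, given the past. So all cells of the block fail with probability at most $2^{-M^{61}}$.

Discard these events for all blocks and all net points. Their total probability is at most $M^3e^{M^5}2^{-M^{61}}\le e^{-N^2}$. We work on the rest of $\Omega_0$. The process $\pi$ is linear in $\pi_s$, and $\Theta_M$ is $M^{2L}$-Lipschitz. Hence for \emph{every} $\pi_s\in E$ there is $i$ with
\begin{equation}\label{eq:allpi}
 \Theta_M(\pi_{t_i})\le M^{300L}\|Q^*\pi\|_{L^2(\mathsf I)}+2M^{-L}\|\pi_s\| .
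\end{equation}

\emph{Step 2: Return to the true adjoint.} The noise cancels in the equation for $\Pi_Mu-v$. By \eqref{eq:galerkin-bounds}, the time derivative of this difference is bounded by $CM^2\|u-v\|$. Also $\|u-\Pi_Mu\|\le C\eta$. Gronwall's inequality gives $\|u_t-v_t\|\le C\eta$ on $\mathsf I$.

Now take $\pi_s=\Pi_Mp_s$, which \eqref{eq:allpi} allows although $p_s$ is not adapted. Put $S=\sup_{\mathsf I}\|p\|$ and $e=\Pi_Mp-\pi$. For $y\in E$,
\[
 \tfrac d{dt}\ip ey=-\ip e{DF_M(v)y}+\ip p{(I-\Pi_M)\sB(u,y)+\Pi_M\sB(u-v,y)}.
\]
By \eqref{eq:E1}, the last term is at most $CM^2\eta S\|y\|_Y$. Gronwall's inequality in the norm dual to $(E,\|\cdot\|_Y)$ gives $|\ip{e_t}y|\le C\eta S\|y\|_Y$. With Lemma~\ref{lem:monomials}, we obtain
\[
 |\ip{p_t}g-\ip{\pi_t}{g^M}|\le CM^{4L}\eta S
\]
for every monomial of length at most $L$, including the $b_j$. So \eqref{eq:allpi} becomes
\begin{equation}\label{eq:true}
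 \Theta(p_{t_i})\le M^{300L}\|Q^*p\|_{L^2(\mathsf I)}+3M^{-L}S .
\end{equation}

\emph{Step 3: Low modes.} There are $O(N^3)$ modes with $n_\phi\le N$. They are orthogonal in $X$ and have norm at least one. Proposition~\ref{prop:generation}(2) therefore gives
\[
 \|\Pi_Np_{t_i}\|\le CN^{3/2}\bigl(e^L\Theta(p_{t_i})+N^{-2}S\bigr).
\]
By \eqref{eq:adjoint}, $\Pi_Np$ varies by at most $CN^2hS=o(S)$ on $\mathsf I$, and $S^2\le2\|p_{s+h}\|^2$. Using \eqref{eq:true}, we get $\sup_{\mathsf I}\|\Pi_Np\|\le M^{301L}\|Q^*p\|_{L^2(\mathsf I)}+S/4$. Hence
\begin{equation}\label{eq:low}
 \sup_{\mathsf I}\|\Pi_Np\|^2\le2M^{602L}\|Q^*p\|_{L^2(\mathsf I)}^2+\tfrac14\|p_{s+h}\|^2 .
\end{equation}

\emph{Step 4: Dissipation.} By \eqref{eq:adjoint},
$\frac d{dt}\|p\|^2\ge\frac34\nu N^2\|p\|^2-\nu N^2\|\Pi_Np\|^2$.
Put $\theta=\nu N^2h$, which tends to zero. Integrating over $\mathsf I$ and using \eqref{eq:low},
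\begin{align*}
 \|p_s\|^2&\le\bigl(e^{-3\theta/4}+\theta/4\bigr)\|p_{s+h}\|^2+2\theta M^{602L}\|Q^*p\|_{L^2(\mathsf I)}^2\\
 &\le e^{-\theta/4}\|p_{s+h}\|^2+M^{602L}\|Q^*p\|_{L^2(\mathsf I)}^2 .
\end{align*}
Iterating over the blocks gives \eqref{eq:goal}.
\end{proof}

\subsection{Generation from one profile}
Write $\partial=\se\cdot\nabla_h$ and $y=\cos z$. For $b=f(x)\cos z\,\se$ we have $w(b)=-\partial f\sin z$. Hence
\begin{equation}\label{eq:square}
 B(b,b)=\sP\bigl((\cos^2z+\sin^2z)f\,\partial f\,\se\bigr)=\sP(f\,\partial f\,\se).
\end{equation}
For the profile \eqref{eq:profile}, it follows that in every $\HH_r$,
\begin{equation}\label{eq:limit}
 \bigl(b^\varepsilon,\varepsilon^{-1}B(b^\varepsilon,b^\varepsilon)\bigr)\longrightarrow(\mathsf s,\mathsf f):=\bigl(y\,\se,\ \sP(\partial\Psi\,\se)\bigr)\qquad(\varepsilon\to0).
\end{equation}

\begin{proposition}\label{prop:pair}
The space $\cG(\mathsf s,\mathsf f)$ contains every mode.
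\end{proposition}

\begin{proof}
Let $\cG_\C$ be its complexification and $\Sigma=\{\pm q_1,\pm q_2,\pm q_3\}$. For $q\in\Sigma$ and $n\ge0$, let $\mathcal I_n(q)$ be the span of the fields $\sP(y^je^{\ii q\cdot x}\mathsf v)$ with $j\ge n$ and $\mathsf v\in\C^2$.

\emph{Step 1: $\mathcal I_n(q)\subset\cG_\C$ for large $n$.} The vectors $k_{s,j}=jq_s+q_{s+1}$ are $(j,1)$, $(-1,j-1)$ and $(1-j,-j)$, with $2\le j\le6$. They are primitive and distinct up to sign. Let $\mathcal S$ consist of them and their negatives. Then
\[
 \mathsf f=\sum_{k\in\mathcal S}\ii\gamma_kk^\perp e^{\ii k\cdot x},\qquad
 \gamma_k=\frac{(k\cdot\se)(k^\perp\cdot\se)}{|k|^2}\hat\Psi_k\ne0,\qquad \gamma_{-k}=\overline{\gamma_k}.
\]
The fields $\mathsf s$ and $y^j\partial^j\mathsf f$ have $w=0$, and $\sB(\mathsf s,y^j\partial^j\mathsf f)=y^{j+1}\partial^{j+1}\mathsf f$. So all the fields $y^j\partial^j\mathsf f$ belong to $\cG$. Taking combinations of the products $\sB(y^j\partial^j\mathsf f,y^{n-j}\partial^{n-j}\mathsf f)$, we see that $\cG$ contains
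\begin{equation}\label{eq:pairs}
 \sP\Bigl[y^n\sum_{k,l\in\mathcal S}\ii^{n+1}P(k\cdot\se,l\cdot\se)\,\gamma_k\gamma_l\,(k\wedge l)\,(l-k)^\perp e^{\ii(k+l)\cdot x}\Bigr]
\end{equation}
for every real homogeneous polynomial $P$ of degree $n$.

Fix nonparallel $k,l\in\mathcal S$, and suppose that $(k\cdot\se)(l'\cdot\se)=(k'\cdot\se)(l\cdot\se)$ with $k',l'\in\mathcal S$. Since $2^{1/3}$ has degree three over $\mathbb Q$, this is an identity between quadratic forms. By unique factorization and primitivity, $(k',l')=\pm(k,l)$. So for every $n\ge|\mathcal S|^2$ we can choose $P$, as a product of linear forms, to retain only these two terms of \eqref{eq:pairs}. They are complex conjugates, and therefore
\[
 \operatorname{Re}\sP\bigl[y^n\ii^{n+1}\gamma_k\gamma_l(l-k)^\perp e^{\ii(k+l)\cdot x}\bigr]\in\cG .
\]
Take $k=k_{s,j+1}$ and $l=-k_{s,j}$ with $2\le j\le5$. Then $k+l=q_s$ and $k\wedge l\ne0$. By the phases in \eqref{eq:profile}, $\gamma_k\gamma_l$ is a nonzero real multiple of $\ii^j$. The four vectors $l-k=-(2j+1)q_s-2q_{s+1}$ are pairwise nonparallel. Thus the four amplitudes span $\C^2$ over $\R$, and $\mathcal I_n(\pm q_s)\subset\cG_\C$.

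\emph{Step 2: Lowering $n$.} Suppose that $n\ge1$ and $\mathcal I_n(q)\subset\cG_\C$ for all $q\in\Sigma$. Each $q\in\Sigma$ is a sum $q'+q''$ of nonparallel elements of $\Sigma$. Choose an odd $n'\ge n$, and put
\[
 f=y^{n'}e^{\ii q'\cdot x}q'\in\mathcal I_n(q'),\qquad g=y^ne^{\ii q''\cdot x}(q'')^\perp\in\mathcal I_n(q'').
\]
Both are fixed by $\sP$, and $w(g)=0$. We have $\int_0^z\cos^{n'}\zeta\,d\zeta=\sin z\,\mathsf r(y)$ for a polynomial $\mathsf r$. Evaluating at $z=\pi/2$ shows that $\mathsf r(0)>0$. The horizontal transport terms in $\sB(f,g)$ lie in $\mathcal I_n(q)$, while
\[
 w(f)\partial_zg=\ii n|q'|^2(1-y^2)\mathsf r(y)\,y^{n-1}e^{\ii q\cdot x}(q'')^\perp .
\]
Hence $\sP(y^{n-1}e^{\ii q\cdot x}(q'')^\perp)\in\cG_\C$. Exchanging $q'$ and $q''$ gives a second, independent polarization. So $\mathcal I_{n-1}(q)\subset\cG_\C$. By downward induction, $\mathcal I_0(q)\subset\cG_\C$ for all $q\in\Sigma$.

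\emph{Step 3: The remaining frequencies.} Call $q$ \emph{full} if $\phi(q,n,\mathsf a)\in\cG_\C$ for all $n\ge1$ and $\mathsf a\in\C^2$. By Step~2, $\pm e_1$ and $\pm e_2$ are full. By (I), a sum of two nonparallel full vectors is full. Starting from $\pm e_1$, adding $\pm e_2$ repeatedly, and then adding $\pm e_1$ repeatedly, we reach every $q$ with both coordinates nonzero. One more step reaches the nonzero points of the axes. Finally, (II) gives $q=0$ and (III) gives the level $n=0$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:obs} gives Assumption~\ref{ass:obs} with $\rho_0=r/2$ and $\gamma=9/5$. So (1) follows from Theorem~\ref{thm:criterion}.

For (2) we run Harris' argument in the form given in \cite{HMHarris}. By (1), there is $\epsilon>0$ such that $\|P_1(u,\cdot)-P_1(u',\cdot)\|_{\TV}\le1$ whenever $\|u\|_{H^1},\|u'\|_{H^1}<\epsilon$. Write $S=V(u)+V(u')$. By \eqref{eq:access} and the product coupling, there are $T\ge2$ and $a\in(0,1)$ such that
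\[
 \|P_T(u,\cdot)-P_T(u',\cdot)\|_{\TV}\le2-2a\qquad\text{if }S\le8C_V .
\]
Put $\theta=a/(2C_V)$ and $\tilde V=1+\theta V$. Since $P_TV\le V/4+C_V$,
\[
 \|P_T(u,\cdot)-P_T(u',\cdot)\|_{\tilde V}\le
 \begin{cases}2-a+\theta S/4,&S\le8C_V,\\ 2+\theta S/2,&S>8C_V.\end{cases}
\]
In both cases this is at most $\varrho(\tilde V(u)+\tilde V(u'))$ for a fixed $\varrho<1$. Integrating against the positive and negative parts of $\mu_1-\mu_2$ gives
\[
 \|\mu_1P_T-\mu_2P_T\|_{\tilde V}\le\varrho\|\mu_1-\mu_2\|_{\tilde V}.
\]
Iteration and the bound $P_tV\le(1+C_V)V$ yield \eqref{eq:gap}.

The probabilities with finite $V$-moment form a complete metric space, so $P_T$ has a unique fixed point $\mu$ among them. Each $\mu P_t$ is also such a fixed point, so $\mu$ is invariant. Finally, $P_t(u,\cdot)\to\mu$ in total variation for every $u\in H^1$, so there is no other invariant probability.
\end{proof}

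\begin{proof}[Proof of Theorem~\ref{thm:scope}]
The hypothesis of Proposition~\ref{prop:generation}, with $r_0=r/2$, consists of finitely many strict inequalities. Each involves finitely many monomials, which depend continuously on the profiles as maps from $\HH_{2r}^m$ to $\HH_r$. The hypothesis therefore persists under small perturbations, and Proposition~\ref{prop:generation}(1) gives (1). Part (2) is immediate from the definition.

By Proposition~\ref{prop:pair}, the pair $(\mathsf s,\mathsf f)$ satisfies the H\"ormander condition. By \eqref{eq:limit} and (1), so does $(b^\varepsilon,\varepsilon^{-1}B(b^\varepsilon,b^\varepsilon))$ for small $\varepsilon\ne0$. This pair generates the same space as $b^\varepsilon$ alone, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:NS}]
The proof of Theorem~\ref{thm:main} used the equation only through global well-posedness, the bounds \eqref{eq:majorant}--\eqref{eq:E2}, and Lemma~\ref{lem:halving}. Well-posedness for Navier--Stokes is classical \cite{KS}, and the bounds hold with the same proofs. For Lemma~\ref{lem:halving}, use
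\[
 \sB(k^\perp e^{\ii k\cdot x},l^\perp e^{\ii l\cdot x})=\ii\,(k\wedge l)\frac{|l|^2-|k|^2}{|q|^2}\,q^\perp e^{\ii q\cdot x},\qquad q=k+l\ne0 .
\]
The coefficient vanishes only when $k$ lies on one of two lines. Two lines cannot cover a $3\times3$ block of lattice points about $q/2$, so a suitable $k$ exists. Finally, for the Fourier forcing in the statement, $\cG$ contains every mode by \cite[Section~4]{HM06}.
\end{proof}

\appendix

\section{Estimates for the primitive equations}

For smooth profiles and $u\in H^1$, equation \eqref{eq:pe} has a unique global solution, with paths in $C([0,\infty);H^1)\cap L^2_{\rm loc}([0,\infty);H^2)$. These solutions form a Markov process \cite{DGTZ,GHKVZ}; see also \cite[Proposition~A.1]{LLL}.

The field $w(f)$ is odd in $z$, so $|\widehat{w(f)}_k|\le|k||\hat f_k|$. Hence
\begin{equation}\label{eq:majorant}
 |\widehat{B(f,g)}_\ell|\le2\sum_k|k||\hat f_k|\,|\ell-k||\hat g_{\ell-k}| .
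\end{equation}
We also use the following bounds, in which $r\ge0$, $\rho>0$ and $s\in\{1,2\}$:
\begin{gather}
 \ip{B(f,g)}g_H=0,\qquad \|B(f,g)\|_H\le C\|f\|_{H^{3/2}}\|g\|_{H^{3/2}},\label{eq:E0}\\
 \|B(f,g)\|_{r,1/2}\le C\|f\|_{r,2}\|g\|_{r,2},\label{eq:E1}\\
 \|\sB(u,y)\|_{H^s}\le C_\rho\|u\|_{\rho,2}\|y\|_{H^{s+1}}.\label{eq:E2}
\end{gather}
The cancellation in \eqref{eq:E0} is incompressibility. The bound in \eqref{eq:E0} follows from
\[
 \|B(f,g)\|_H\le\|f\|_{L^6}\|\nabla g\|_{L^3}+\|w(f)\|_{L^\infty_zL^4_x}\|\partial_zg\|_{L^2_zL^4_x}
\]
and Sobolev embedding. Estimate \eqref{eq:E1} follows from \eqref{eq:majorant}, the subadditivity of $|\ell|^\alpha$, and the product law $H^1\cdot H^1\subset H^{1/2}$ in dimension at most three. Estimate \eqref{eq:E2} follows from \eqref{eq:majorant} and Young's convolution inequality.

\begin{lemma}\label{lem:local}
Let $b_j\in\HH_{\rho,4}$, and let $r(t)$ be one of the functions $0$, $\rho$ and $\min\{\rho,\nu t/2\}$. For each $R\ge1$ there are $T_R\in(0,1]$ and $C_R$ such that, if $T\le T_R$, $\|u\|_{r(0),2}\le R$ and $\|\omega\|_\infty\le1$, then
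\[
 \sup_{t\le T}\|\Phi_t(u,\omega)\|_{r(t),2}\le\|u\|_{r(0),2}+C_R\bigl(T^{1/4}+\|\omega\|_\infty\bigr).
\]
Moreover, $\Phi_T$ is a $C^2$ map into $H^2$ near $\{\|u\|_{H^2}\le R,\ \|\omega\|_\infty\le1\}\subset H^2\times\Omega_T$. Its first two derivatives are bounded by $C_R$ on this set.
\end{lemma}

\begin{proof}
The mild form of \eqref{eq:pe} is
\[
 u_t=e^{-\nu tA}u+\zeta_t-\int_0^te^{-\nu(t-s)A}B(u_s,u_s)\,ds,\qquad
 \zeta_t=Q\omega_t-\nu\int_0^tAe^{-\nu(t-s)A}Q\omega_s\,ds,
\]
and $\|\zeta_t\|_{\rho,2}\le C\|\omega\|_\infty$. As in \cite{FT}, we use that
\[
 r(t)|\ell|^\alpha-\nu(t-s)|\ell|^2\le r(s)|\ell|^\alpha-\tfrac\nu2(t-s)|\ell|^2 .
\]
It follows that $e^{-\nu(t-s)A}$ maps $\HH_{r(s),1/2}$ to $\HH_{r(t),2}$ with norm at most $C(t-s)^{-3/4}$. By \eqref{eq:E1}, the integral term is a quadratic map of norm at most $CT^{1/4}$ for the norm $\sup_t\|u_t\|_{r(t),2}$. For small $T_R$, the right-hand side is thus a $\frac12$-contraction on a ball whose radius depends only on $R$ and $Q$. This gives the bound. The map is quadratic in the unknown and linear in $(u,\omega)$. The implicit function theorem, with $r=0$, gives the derivative bounds.
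\end{proof}

\begin{lemma}\label{lem:dep}
If $u^n\to u$ in $H^1$, then almost surely the solutions driven by the same noise converge in $L^2(0,T;H^2)$, for every $T$.
\end{lemma}

\begin{proof}
The difference $y=u^n_t-u_t$ solves $\partial_ty+\nu Ay+\sB(u,y)+B(y,y)=0$. By \eqref{eq:E0} and interpolation,
\[
 \tfrac d{dt}\|y\|_{H^1}^2+\nu\|y\|_{H^2}^2\le C\|u\|_{H^{3/2}}^4\|y\|_{H^1}^2+C\|y\|_{H^1}\|y\|_{H^2}^2 .
\]
Here $\int_0^T\|u_t\|_{H^{3/2}}^4dt<\infty$ almost surely. The last term is absorbed as long as $\|y\|_{H^1}$ is small. Gronwall's inequality and a continuity argument finish the proof.
\end{proof}

\section{Anti-concentration of Brownian signatures}\label{app:B}

With $W^0_t=t$ and $\ww=(i_1,\dots,i_k)$, let
\[
 I_\ww(t)=\int_{0<s_1<\dots<s_k<t}dW^{i_1}_{s_1}\cdots dW^{i_k}_{s_k}
\]
in the It\^o sense, with $I_\varnothing=1$. We use the following case of \cite[Theorem~8]{CW}. There is an absolute constant $C_0$ such that every nonzero polynomial $f$ of degree at most $d$, in any finite number of independent standard Gaussian variables, satisfies
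\begin{equation}\label{eq:CW}
 \PP\{|f|\le\epsilon\,\E|f|\}\le C_0d\,\epsilon^{1/d},\qquad\epsilon>0 .
\end{equation}

\begin{lemma}\label{lem:CW}
Let $K\ge1$, $0<\tau\le1$ and $Z(t)=\sum_{|\ww|\le K}c_\ww I_\ww(t)$, with deterministic real coefficients. With probability at least $3/4$,
\[
 |c_\ww|\le(8C_0K)^K\bigl(2(K+1)^3/\tau\bigr)^{|\ww|+1}\|Z\|_{L^2(0,\tau)}\qquad\text{for all }|\ww|\le K .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Mean square.} This step is a variant of \cite[Lemma~B.1]{LLL}. Encode a word by its nonzero letters $i=(i_1,\dots,i_l)$ and by the numbers $a=(a_0,\dots,a_l)$ of zeros before, between and after them. Then $|\ww|=|a|+l$. With $s_0=0$ and $s_{l+1}=t$,
\[
 I_\ww(t)=\int_{0<s_1<\dots<s_l<t}\prod_{j=0}^l\frac{(s_{j+1}-s_j)^{a_j}}{a_j!}\,dW^{i_1}_{s_1}\cdots dW^{i_l}_{s_l}.
\]
Terms with different $i$ are orthogonal. Put $\Xi=\|Z\|_{L^2(0,\tau)}^2$. In the gap variables $\sigma_j=s_{j+1}-s_j\ge0$, It\^o's isometry gives
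\[
 \E\,\Xi=\sum_i\int_{\sigma_0+\dots+\sigma_l<\tau}P_i(\sigma)^2\,d\sigma,\qquad P_i(\sigma)=\sum_ac_{\ww(i,a)}\frac{\sigma^a}{a!}.
\]
Each simplex contains the cube $[0,\delta]^{l+1}$ with $\delta=\tau/(K+1)$. For a polynomial $q$ of degree at most $K$ on $[0,\delta]$, the Legendre expansion and Markov's inequality give
\[
 \|q\|_\infty\le(K+1)\delta^{-1/2}\|q\|_{L^2},\qquad \|q'\|_\infty\le2K^2\delta^{-1}\|q\|_\infty .
\]
Hence $|q^{(j)}(0)|\le(2(K+1)^3/\tau)^{j+1}\|q\|_{L^2}$. Apply this in each variable to $c_{\ww(i,a)}=\partial^aP_i(0)$. We obtain
\[
 |c_\ww|\le\bigl(2(K+1)^3/\tau\bigr)^{|\ww|+1}(\E\,\Xi)^{1/2}.
\]

\emph{Step 2: Small balls.} We may assume that $\E\,\Xi>0$. The variable $\Xi\ge0$ lies in the sum of the Wiener chaoses of order at most $2K$. Its conditional expectations, given the first $n$ Gaussian coordinates of $W$, are nonnegative polynomials of degree at most $2K$. They have the same mean as $\Xi$ and converge to it almost surely. Applying \eqref{eq:CW} and passing to the limit gives
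\[
 \PP\bigl\{\Xi<(8C_0K)^{-2K}\E\,\Xi\bigr\}\le1/4 .
\]
Together with Step~1, this proves the lemma.
\end{proof}

\end{document}
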